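# Diffeomorphisms act on positive scalar curvature metrics through connective K-theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** Frenck proved that the action of a diffeomorphism on the space $\mathcal R^+(M)$ of positive scalar curvature (psc) metrics depends only on the bordism class of its mapping torus. We show that it depends only on the fundamental class of the mapping torus. This class lies in $ko_*(B\pi_1M)$ for spin manifolds and in $H_*(B\pi_1M;\mathbb Z)$ for oriented totally non-spin manifolds. This determines the kernel of the orientation-preserving action for every simply connected manifold of dimension at least 6, and answers a question of Frenck. We also prove analogues for the higher homotopy groups of $\mathrm{Diff}(M)$, in a range growing linearly with the dimension.

## 1. Results

Let $M$ be a closed connected manifold of dimension $n\ge6$ with $\mathcal R^+(M)\neq\emptyset$ and fundamental group $\pi$. We treat two cases in parallel.

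| | $G$ | $\mathsf h$ | $\mathbb P$ | $r=\dim\mathbb P$ | $H$ |
|---|---|---|---|---|---|
| $M$ spin | $\mathrm{Spin}$ | $ko$ | $\mathbb{HP}^2$ | 8 | $PSp(3)$ |
| $M$ oriented, universal cover not spin | $\mathrm{SO}$ | $H\mathbb Z$ | $\mathbb{CP}^2$ | 4 | $SU(3)\rtimes\mathbb Z/2$ |

The group $H$ acts isometrically on $\mathbb P$, and a *$\mathbb P$-bundle* always has structure group $H$. The tangential 2-type of $M$ is $\theta\colon B=BG\times B\pi\to BO$. Let
$$o\colon\Omega^G_*(B\pi)\to\mathsf h_*(B\pi)$$
be the orientation. For simply connected spin manifolds it is the $\alpha$-invariant.

Pulling back metrics defines homomorphisms
$$\Theta_k\colon\pi_{k+1}B\mathrm{Diff}^\theta(M)\longrightarrow\pi_k\,\mathrm{hAut}(\mathcal R^+(M)),\qquad k\ge0 .$$
An element $\xi$ of the source is an $M$-bundle $E_\xi\to S^{k+1}$ with a fibrewise $\theta$-structure. The bounding stable framing of the sphere gives a class $[E_\xi]\in\Omega^G_{n+k+1}(B\pi)$. For $k=0$, the source is the structured mapping class group and $E_\xi$ is the mapping torus.

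### Previous results

* If $\Theta_k(\xi)$ is trivial, then $E_\xi$ has a fibrewise psc metric, and hence a psc metric. In the spin case this forces $\alpha(E_\xi)=0$ (Hitchin [Hi]).
* Frenck [F] constructed a homomorphism $\mathcal{SE}\colon\Omega^G_{n+1}(B\pi)\to\pi_0\mathrm{hAut}(\mathcal R^+(M))$ with $\Theta_0(\xi)=\mathcal{SE}[E_\xi]$. He determined the kernel of $\Theta_0$ for simply connected spin 7-manifolds. He asked whether $\alpha(W)=0$ implies $\mathcal{SE}(W)=\mathrm{id}$ for all simply connected spin $M$. In 2025, Ebert [E, §3.1] described the gap between Frenck's sufficient condition and the necessary condition above as wide open.
* Ebert and Randal-Williams [ERW2] factored the action through the Madsen–Tillmann spectrum for certain manifolds with boundary. Bantje [Bj, Theorem 10.4.1] did so for closed manifolds of dimension $n\ge5$. Thus $\Theta_k$ factors through $\pi_{k+1}MT\theta(n)$.
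* Ebert and Wiemeler [EW] used $\mathbb{HP}^2$-bundles to prove $\mathcal R^+(M)\simeq\mathcal R^+(S^n)$ for simply connected spin $M$. That result concerns the homotopy type and not the action. Li [Li] constructs fibrewise psc metrics on certain Cayley plane bundles over $S^8$.

### New results

**Theorem A.** *For every $n\ge6$ and every $\pi$, the homomorphism $\mathcal{SE}$ is trivial on $\ker o$. Hence $\Theta_0(\xi)$ depends only on $o[E_\xi]\in\mathsf h_{n+1}(B\pi)$.*

**Corollary B.** *Let $M$ be simply connected, $n\ge6$, and let $f$ be an orientation-preserving diffeomorphism with mapping torus $T_f$.*

1. *If $M$ is spin, then $\ker\mathcal{SE}=\ker\alpha$, and*
$$f^*\simeq\mathrm{id}\iff f^*\text{ fixes some component of }\mathcal R^+(M)\iff\alpha(T_f)=0 .$$
2. *If $M$ is not spin, then $f^*\simeq\mathrm{id}$.*

Part 1 answers Frenck's question. It also shows that $\pi_0\mathrm{Diff}^+(M)$ acts through a subgroup of the cyclic group $KO_{n+1}$, and so acts trivially for $n\equiv2,4,5,6\pmod 8$.

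**Theorem C.** *Let $k\ge1$.*

1. *Suppose $n\ge r+6$ and $k\le n-\max(r,6)$. Then $\Theta_k(\xi)$ depends only on the bordism class $[E_\xi]$. It has finite order if $o[E_\xi]$ does.*
2. *Suppose $n\ge2r+6$, $k\le n-2r+1$ and $o[E_\xi]=0$. Then $\Theta_k(\xi)$ has finite odd order. It vanishes if $B\pi$ is stably a wedge of spheres, for example if $\pi$ is trivial, free or free abelian.*

This gives a version of Stolz's theorem [S1] for families.

**Corollary D.** *Let $M$ be simply connected. If $M$ is spin, $n\ge22$ and $0\le k\le n-15$, then*
$$\Theta_k(\xi)\text{ is trivial}\iff E_\xi\to S^{k+1}\text{ has a fibrewise psc metric}\iff\alpha(E_\xi)=0.$$
*If $M$ is not spin, $n\ge14$ and $1\le k\le n-7$, then $\pi_k\mathrm{Diff}(M)\to\pi_k\mathrm{hAut}(\mathcal R^+(M))$ is zero.*

We make no claim for other tangential 2-types or for larger $k$.

Theorem A needs isotopies of psc metrics, whereas a psc metric on $W$ only supplies concordances. We obtain the isotopies by sweeping out $W$ by psc hypersurfaces (§§2–4). Theorem C uses cobordism categories (§§5–6). The use of projective plane bundles goes back to Stolz and, for spaces of metrics, to [EW]. The use of Baas–Sullivan theory follows Jung and Führing [Fü1].

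## 2. Sweepouts

Put $d=n+1$ and $I=[0,1]$. Let $\varphi\colon S^{p-1}\times D^q\to N^n$ be an embedding with $q\ge3$. The surgery map $\mathcal S_\varphi$ deforms a psc metric on $N$ to the standard form $g_\circ+g_{\rm tor}$ (round plus torpedo) on the image of $\varphi$. It then replaces that piece by $g_{\rm tor}+g_\circ$ on $D^p\times S^{q-1}$ [GL, Ch].

We use Frenck's theorem in the following form [F, Theorem 3.6 and its proof]. Every $\theta$-cobordism $V\colon N\leadsto M$, with no condition on $N$, determines a homotopy class $\mathcal S_V\colon\mathcal R^+(N)\to\mathcal R^+(M)$, and:

* **(F1)** $\mathcal S_V$ is natural for diffeomorphisms of $N$, and depends only on the $\theta$-bordism class of $V$ relative to the boundary.
* **(F2)** If $T$ is the trace of $\varphi$ and $q\ge3$, then $\mathcal S_{T\cup V}=\mathcal S_V\circ\mathcal S_\varphi$.
* **(F3)** $\mathcal{SE}(W)=\mathcal S_{M\times I\sqcup W}$.

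For a symmetric form $A$ on a Euclidean space, put $\sigma(A)=(\operatorname{tr}A)^2-|A|^2$. Write $A_\nu$ for the restriction of $A$ to $\nu^\perp$.

Let $F$ be a smooth function on a Riemannian manifold. Call a unit tangent vector $\nu$ at $x$ *normal* if $\nabla F(x)\in\mathbb R\nu$. At a critical point, every unit vector is normal. Define
$$\kappa_F(\nu)=|\nabla F|^2\big(\mathrm{scal}-2\,\mathrm{Ric}(\nu,\nu)\big)+\sigma\big((\nabla^2F)_\nu\big).$$
For normal $\nu$ at a regular point, the Gauss equation says that $\kappa_F(\nu)$ is $|\nabla F|^2$ times the scalar curvature of the level set.

**Definition 2.1.** A *psc sweepout* of a closed manifold is a metric $g$ together with a function $F$ such that $\kappa_F(\nu)>0$ for all normal $\nu$.

This condition is invariant under rescaling $g$, and under multiplying $F$ by a nonzero constant. It is $C^2$-open, because limits of normal vectors are normal.

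**Theorem 2.2.** *If a closed $\theta$-manifold $W^d$ has a psc sweepout, then $\mathcal{SE}(W)=\mathrm{id}$.*

*Proof.* **Step 1: an invariant of domains.** Let $D\subset W$ be a compact domain with smooth boundary and closed complement $D^c$, and let $h\in\mathcal R^+(\partial D)$. Let $\Phi(D,h)$ be the homotopy class of the self-map
$$g\longmapsto\mathcal S_{M\times I\sqcup D^c}(g\sqcup h)$$
of $\mathcal R^+(M)$. It is invariant under isotopies of $(D,h)$. We have $\Phi(\emptyset)=\mathcal{SE}(W)$ and $\Phi(W)=\mathrm{id}$.

Call $(D',h')$ an *elementary enlargement* of $(D,h)$ if $D'=D\cup T$ for the trace $T$ of a surgery with $q\ge3$, the metric $h$ is in standard form there, and $h'$ arises by the standard replacement. In this case
$$\Phi(D,h)=\Phi(D',h')\qquad\text{and}\qquad\Phi(D^c,h)=\Phi(D'^c,h').\tag{1}$$
The first equality is (F2). For the second, (F2) writes $\Phi(D'^c,h')$ as
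$$g\longmapsto\mathcal S_{M\times I\sqcup(T\cup T^{\rm op}\cup D)}(g\sqcup h).$$
The double $T\cup T^{\rm op}$ is $\theta$-bordant to a cylinder relative to the boundary, so (F1) gives the claim.

Perturb $F$ to a Morse function with distinct critical values. Give its level sets their induced metrics. Then $\Phi(\{F\le t\})$ is constant between critical values. It remains to show that it does not change at a critical point.

**Step 2: the Hessian.** The set
$$\Gamma=\{A:\operatorname{tr}A_\nu>|A_\nu|\text{ for all unit }\nu\}$$
is open and convex. It contains all positive semidefinite forms of rank at least 3.

Every $A\in\Gamma$ has at least three positive eigenvalues. Otherwise, let $\nu$ be an eigenvector for the largest eigenvalue. Then $A_\nu$ has at most one positive eigenvalue, so $\operatorname{tr}A_\nu\le|A_\nu|$.

At a critical point, the Hessian $A$ satisfies $\sigma(A_\nu)>0$ for all $\nu$. So $\operatorname{tr}A_\nu$ has constant sign, and $A$ or $-A$ lies in $\Gamma$. By the symmetry of (1), we may replace $F$ by $-F$ and assume $A\in\Gamma$. Let $A$ have $p$ negative and $q\ge3$ positive eigenvalues, and normalise the critical value to 0.

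**Step 3: a model.** Suppose $p\ge1$. Choose a rotationally symmetric metric $e^1$ and rotationally symmetric functions $\rho^1_\pm$ on $\mathbb R^p$ with these properties:

* On $\{|z|\le2\}$, the metric $e^1$ is a torpedo in which $\{1\le|z|\le2\}$ is the cylinder $S^{p-1}\times[1,2]$. For $|z|\ge3$ it is Euclidean.
* The function $\rho^1_+$ is positive, equals 1 for $|z|\le2$, and equals $|z|^2$ for $|z|\ge3$.
* The function $\rho^1_-$ is negative for $|z|<1$ and has a simple zero at $|z|=1$. It is concave in $|z|\in[1,2]$ and equals $\rho^1_+$ for $|z|\ge3/2$.

Let $(e^t,\rho^t_\pm)$, $t\in I$, interpolate linearly from the Euclidean metric and $\rho^0_\pm=|z|^2\pm1$. Zero is a regular value of each $\rho^t_\pm$. Consider the hypersurfaces
$$\{|w|^2=\delta^2\rho^t_\pm(z),\ |z|\le4\}\subset(\mathbb R^p,e^t)\times\mathbb R^q.\tag{2}$$
Along them, the function $|w|^2-\delta^2\rho^t_\pm$ has gradient $O(\delta)$ and Hessian $(0\oplus2\,\mathrm{Id}_q)+O(\delta^2)$. Hence
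$$\kappa\ge4(q-1)(q-2)-O(\delta^2).$$
Fix $\delta>0$ so small that all the hypersurfaces (2) are psc and lie in $\{|w|<1\}$, and that the Hessian $A'$ of $Q=|w|^2-\delta^2|z|^2$ lies in $\Gamma$. For $p=0$, put $Q=|w|^2$.

**Step 4: normal form.** Take normal coordinates $x=(z,w)$ along the negative and positive eigenspaces of $A$. The segment from $A$ to $A'$ lies in $\Gamma$ and consists of nondegenerate forms.

As in [BH], choose a logarithmic cutoff $\tau$. It takes values in $[0,1]$, equals 1 near 0, is supported in $\{|x|\le\eta\}$, and satisfies $|x||d\tau|+|x|^2|d^2\tau|=o(1)$ as $\eta\to0$. Put
$$F'=(1-\tau)F+\tau Q,\qquad g'=(1-\tau)g+\tau g_{\rm eucl}.$$
Since $g-g_{\rm eucl}=O(|x|^2)$, the curvature of $g'$ is bounded independently of $\eta$, and its Christoffel symbols are $O(|x|)$. With $A_\tau=(1-\tau)A+\tau A'$, we have on $\{|x|\le\eta\}$
$$\nabla F'=A_\tau x+o(1)|x|,\qquad\nabla^2F'=A_\tau+o(1).$$
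For small $\eta$, the pair $(g',F')$ is therefore a psc sweepout with no new critical points.

We make this change at all critical points at the outset. After rescaling, we may assume that $g$ is Euclidean and $F=Q$ near the box $\{|z|\le4,\ |w|\le1\}$. We may also assume that 0 is the only critical value in $[-\delta^2,\delta^2]$.

**Step 5: crossing the critical level.** If $p=0$, a disc with round boundary appears. Up to isotopy, this is an elementary enlargement.

For $p\ge1$, define $D^t_\pm$ to be $\{|w|^2\le\delta^2\rho^t_\pm\}$ inside the box and $\{F\le\pm(1-t)\delta^2\}$ outside it. Give $\partial D^t_\pm$ the metric induced by $e^t+|dw|^2$ inside the box and by $g$ outside. These metrics are psc by Step 3. So we have isotopies starting at the sublevel sets $\{F\le\pm\delta^2\}$.

The domain $D^1_+$ is $D^1_-$ with a $p$-handle attached in the coordinates $(z,w)$. The two boundaries coincide, with their metrics, except over $\{|z|\le2\}$. There they are
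$$\big(S^{p-1}\times D^q,\ g_\circ+\gamma\big)\qquad\text{and}\qquad\big(D^p\times S^{q-1},\ g_{\rm tor}+\delta^2g_\circ\big).$$
Here $\gamma=ds^2+a(s)^2g_\circ$ is induced on a convex hypersurface of revolution. So $a$ is concave, $a'''(0)<0$, and $a=\delta$ near the boundary.

Both metrics contain the cylinder $S^{p-1}\times S^{q-1}\times[3/2,2]$. Lengthen it, and let the radius of $S^{q-1}$ change slowly along it from $\delta$ to 1. At the same time, rescale the factor $D^q$, respectively $S^{q-1}$, of the inner piece. This is an isotopy of both psc metrics that keeps them equal outside the inner pieces.

Finally, after equalising lengths, interpolate linearly between the rescaled $a$ and the standard torpedo profile. Concavity and $a'''(0)<0$ persist, so the metrics remain psc. We have reached an elementary enlargement, and (1) finishes the proof. ∎

## 3. Constructing sweepouts

Give $\mathbb P$ the symmetric metric with sectional curvatures in $[1,4]$, and put $a=r/2$. Let $\phi$ be $\sin^2$ of the distance from a point, and put $c=1-\phi$. The standard formulas are
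$$\mathrm{Ric}=5a-4,\qquad|\nabla\phi|^2=4c(1-c),\qquad\tfrac12\nabla^2\phi=(2c-1)\Pi+c\,\Pi'.$$
Here $\Pi$ and $\Pi'$ are complementary orthogonal projections of rank $a$. For $0<c<1$, the image of $\Pi$ is the complex or quaternionic line through $\nabla\phi$. On the cut locus $c=0$, it is the normal space of the cut locus.

**Lemma 3.1.** *On $\mathbb P\times\mathbb R^b$, let $F=s\phi+\ell$, where $s\in\mathbb R$, $\ell$ is linear, and $(s,\ell)\ne0$. Then $\kappa_F(\nu)\ge0$ for all normal $\nu$. Equality requires $\mathbb P=\mathbb{CP}^2$, $\ell=0$, $c=0$ and $\Pi\nu=\nu$.*

*Proof.* We have $\mathrm{scal}-2\mathrm{Ric}(\nu,\nu)\ge m:=(2a-2)(5a-4)$, and $m>2a^2$ for $a=2,4$. This settles the case $s=0$, so assume $s=1$. At $c=1$ the Hessian is semidefinite of rank $2a\ge3$, so $\kappa_F>0$.

For $c<1$ we have $c\,\Pi'\nu=0$. Put $\tau=1-|\Pi\nu|^2$. The possibly nonzero eigenvalues of $\frac12(\nabla^2F)_\nu$ are $\tau(2c-1)$ once, $2c-1$ with multiplicity $a-1$, and $c$ with multiplicity $a$. Thus
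$$\tfrac14\kappa_F\ge m\big(c(1-c)+\tfrac14|\ell|^2\big)+(a-1)(a-2+2\tau)(2c-1)^2+2a(a-1+\tau)c(2c-1)+a(a-1)c^2.$$
The third term is at least $-2a^2c(1-c)$, and is absorbed by the first. The sum can vanish only if $c=0$, $\ell=0$, $a=2$ and $\tau=0$. ∎

Let $P_1,\dots,P_s$ be closed total spaces of $\mathbb P$-bundles, and put $P_J=\prod_{i\in J}P_i$. A *decomposition* of a closed manifold $W$ is a smooth partition of unity $\lambda_1,\dots,\lambda_s$ together with diffeomorphisms
$$A_J:=\{\lambda_i>0\text{ for all }i\in J\}\cong P_J\times B_J\qquad(J\neq\emptyset)$$
such that:

* **(D1)** For $J'\subset J$, the inclusion $A_J\subset A_{J'}$ is the product of $\mathrm{id}_{P_{J'}}$ with an embedding $P_{J\setminus J'}\times B_J\to B_{J'}$.
* **(D2)** Every $\lambda_i|_{A_J}$ is pulled back from $B_J$.
* **(D3)** The function $\sum_i i\lambda_i$ has no critical point in $A_J$ when $|J|\ge2$.

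A closed $\mathbb P$-bundle has a decomposition with $s=1$.

**Proposition 3.2.** *A closed manifold $W$ of dimension at least 5 with a decomposition has a psc sweepout.*

*Proof.* **A compatible metric.** Give each $P_i$ a connection metric, and choose any metrics $h_J$ on $B_J$. Put $\eta=1/(4s)$. Let $\beta\colon I\to I$ be smooth, zero near 0 and equal to 1 on $[\eta,1]$. Define
$$g=\sum_{J\ne\emptyset}\ \prod_{i\in J}\beta(\lambda_i)\prod_{i\notin J}\big(1-\beta(\lambda_i)\big)\cdot(g_{P_J}+h_J).$$
The coefficients sum to 1, since at each point some $\lambda_i\ge1/s$. Consider the set where $\lambda_i>\eta$ for all $i\in J$. By (D1) and (D2), $g$ is there the product of $g_{P_J}$ with a metric on an open subset of $B_J$. In particular, it is a connection metric with fibre $\mathbb P^J$.

**A compatible function.** The set $O_i=\{\lambda_i>1-\eta\}$ is a $\mathbb P$-bundle over a manifold of dimension $b=\dim W-r$. On it, $\lambda_j<\eta$ for $j\ne i$. By (D3), the critical points of $\sum i\lambda_i$ lie in the compact sets $\{\lambda_i=1\}\subset O_i$. Perturb this function, with compact support in the $O_i$, to a function $f$ that is pulled back from a Morse function on the base of each $O_i$.

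Near each of the finitely many critical fibres, change the base metric and the connection so that a neighbourhood becomes a Riemannian product $\mathbb P\times U$. Here $U\subset\mathbb R^b$ is a closed ball in which 0 is the only critical point. If $b>0$, we also arrange that $\Delta f(0):=\operatorname{tr}\nabla^2f(0)\ne0$.

**Shrinking the fibres.** On $\{\lambda_i>\eta\}$, let $\gamma_i$ be the component of $g$ along the $i$-th family of $\mathbb P$-fibres. Choose a smooth $\psi\colon I\to I$ equal to 1 on $[0,2\eta]$ and to 0 on $[3\eta,1]$. Put
$$u_i=\epsilon+(1-\epsilon)\psi(\lambda_i),\qquad g_\epsilon=g+\sum_i(u_i^2-1)\gamma_i .$$
At every point $\min_iu_i=\epsilon$. The $u_i$ are bounded in $C^2$. Since $\psi(\lambda_i)$ is smooth and nonnegative, $|du_i|^2\le Cu_i$ with $C$ independent of $\epsilon$.

Outside the sets $\mathbb P\times U$, the differential $df$ is bounded away from zero. Near such a point $x$, put $J=\{i:\lambda_i(x)>\eta\}$. A level set of $f$ is locally a $\mathbb P^J$-bundle over a level set in the base, with its fibre factors scaled by the functions $u_i$ on the base. By O'Neill's formula [Be, Chapter 9], its scalar curvature is
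$$\sum_{i\in J}\frac{\mathrm{scal}(\mathbb P)}{u_i^2}+O\Big(1+\sum_{i\in J}\Big(\frac{|\nabla^2u_i|}{u_i}+\frac{|du_i|^2}{u_i^2}\Big)\Big)\ \ge\ \frac{\mathrm{scal}(\mathbb P)}{\epsilon^2}-\frac{C'}{\epsilon}.$$
This is positive for small $\epsilon$.

**The critical fibres.** On $\mathbb P\times U$ we have $g_\epsilon=\epsilon^2g_{\mathbb P}+|dy|^2$. Replace $f$ there by
$$F=f(y)+\epsilon\chi(y)\phi,$$
where $\chi$ is supported in the interior of $U$ and equals $-\operatorname{sign}\Delta f(0)$ near 0. If $b=0$, then $\mathbb P=\mathbb{HP}^2$ and we take $\chi=1$.

Rescale the metric by $\epsilon^{-2}$ and the function by $\epsilon^{-1}$. In orthonormal frames of $\mathbb P\times\mathbb R^b$, the gradient and Hessian become
$$(\chi\nabla\phi,\nabla f)+O(\epsilon)\qquad\text{and}\qquad(\chi\nabla^2\phi\oplus0)+O(\epsilon).$$

Suppose $\kappa\le0$ at normal vectors $\nu_\epsilon$ over points $y_\epsilon$, along a sequence $\epsilon\to0$. Pass to limits $\nu$ and $y$. Lemma 3.1 applies to $\chi(y)\phi+df_y$, because $(\chi(y),df_y)\ne0$. It forces $\mathbb P=\mathbb{CP}^2$, $y=0$, $c=0$ and $\Pi\nu=\nu$.

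For small $\epsilon$, the function $\chi$ is then constant near $y_\epsilon$. The rescaled gradient is exactly that of $\chi\phi+df_{y_\epsilon}$. The rescaled Hessian is $A+\epsilon A'$, with $A=\chi\nabla^2\phi$ and $A'=\nabla^2f$. Using Lemma 3.1 for the term of order zero,
$$\kappa\ge2\epsilon\big(\operatorname{tr}A_{\nu_\epsilon}\operatorname{tr}A'_{\nu_\epsilon}-\langle A_{\nu_\epsilon},A'_{\nu_\epsilon}\rangle\big)+O(\epsilon^2).$$
In the limit, $\operatorname{tr}A_\nu=-2\chi(0)$, $\operatorname{tr}A'_\nu=\Delta f(0)$ and $\langle A_\nu,A'_\nu\rangle=0$. So $\kappa\ge\epsilon\,(4|\Delta f(0)|+o(1))>0$, a contradiction. Hence $(g_\epsilon,F)$ is a psc sweepout for small $\epsilon$. ∎

## 4. Proof of Theorem A and Corollary B

Let $\Psi\colon\Omega^G_{*-r}(X\times BH)\to\Omega^G_*(X)$ send a manifold to the total space of its $\mathbb P$-bundle. For $X$ a point, $\operatorname{im}\Psi=\ker o$. This is due to Stolz and Kreck–Stolz [S1, KS] in the spin case, and to Führing [Fü2, Theorem 1.3] in the oriented case. By naturality, it also holds when $X$ is stably a wedge of spheres.

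**Lemma 4.1.** *For any $X$, every element of $\ker o$ has an odd multiple in $\operatorname{im}\Psi$.*

*Proof.* The map of spectra inducing $\Psi$ lifts to
$$\hat\Psi\colon MG\wedge\Sigma^rBH_+\to\operatorname{fib}(MG\to\mathsf h).$$
It suffices to show that $\hat\Psi$ has a 2-local section. In the spin case this is Stolz's splitting theorem [S2].

In the oriented case, Führing proves that $\hat\Psi$ is a split surjection of comodules in mod 2 homology, and that the Adams spectral sequence of its source collapses [Fü2, Theorems 2.2 and 2.3]. Both spectra are 2-locally wedges of Eilenberg–Mac Lane spectra of finite type. Only the groups $\mathbb Z_{(2)}$ and $\mathbb Z/2$ occur: for the source by the collapse, and for the target by Wall's computation of $\Omega^{SO}_*$. Every comodule map between such wedges is induced by a map of spectra. Realise the comodule section. Its composite with $\hat\Psi$ is a mod 2 homology isomorphism, and hence a 2-local equivalence. ∎

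**Lemma 4.2.** *If $x\in\ker o$, then some $2^Nx$ is represented by a manifold with a decomposition.*

*Proof.* Invert 2. There are $\mathbb P$-bundles $P_i$ such that
$$\Omega^{SO}_*=\mathbb Z[\tfrac12][P_1,P_2,\dots],\qquad\text{respectively}\qquad\Omega^{\rm Spin}_*=\mathbb Z[\tfrac12][\beta,P_1,P_2,\dots],$$
where $\beta$ is the K3 surface ([Fü2] and [KS, Proposition 4.2]). Let $\Omega^{\mathscr P}$ be the Baas–Sullivan theory with singularities $P_1,P_2,\dots$ [Ba]. The sequence is regular, so the coefficients are $\mathbb Z[\frac12]$, respectively $\mathbb Z[\frac12][\beta]$.

The map $\Omega^G\to\Omega^{\mathscr P}$ can be identified with $o$. In the oriented case this is clear from the coefficients. In the spin case, the Conner–Floyd isomorphism [HH] gives a map of homology theories
$$KO_*(X)=\Omega^{\rm Spin}_*(X)[\beta^{-1}]/(P_1,P_2,\dots)\longrightarrow\Omega^{\mathscr P}_*(X)[\beta^{-1}].$$
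It is bijective on coefficients, and so is an isomorphism. Now take connective covers of the representing spectra. There is no phantom ambiguity in the maps from $M\mathrm{Spin}[\frac12]$, since it has only even cells and $KO[\frac12]$ has only even homotopy groups.

So some $2^Nx=[W_0]$ vanishes in the integral theory $\Omega^{\mathscr P}_*(X)$. By definition, there is then a compact $G$-manifold $Z\to X$ with corners and with faces $W_0,\partial_1Z,\dots,\partial_sZ$. The face $W_0$ is disjoint from the others, and there are compatible identifications $\bigcap_{i\in J}\partial_iZ\cong P_J\times Z_J$.

Choose collars that avoid $W_0$ and are compatible with these products ([Ba, §2], [Bo, Chapter 1]). Their coordinates $t_i$ give
$$\{t_i<1\text{ for }i\in J\}\cong P_J\times Z_J\times[0,1)^J,$$
and every $t_j$ is independent of the $P_J$-coordinate.

Let $\chi$ be smooth with $\chi(0)=2$, $\chi'<0$ on $[0,1)$, and $\chi=0$ on $[1,\infty)$. Put $\lambda_i=\chi(t_i)$, extended by zero, and let $W=\{\sum\lambda_i=1\}$. This is a smooth closed hypersurface, and $\{\sum\lambda_i\le1\}$ is a bordism from $W_0$ to $W$.

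Properties (D1) and (D2) are inherited from $Z$. Where $\lambda_i,\lambda_j>0$ with $i\ne j$, the vector $\partial_{t_i}/\chi'(t_i)-\partial_{t_j}/\chi'(t_j)$ is tangent to $W$. The derivative of $\sum_l l\lambda_l$ along it is $i-j\neq0$, which gives (D3). ∎

*Proof of Theorem A.* Let $o(x)=0$. By Lemmas 4.1 and 4.2, both an odd multiple of $x$ and some $2^Nx$ are represented by manifolds with decompositions. By Proposition 3.2 and Theorem 2.2, both lie in $\ker\mathcal{SE}$. Hence so does $x$. ∎

*Proof of Corollary B.* Every orientation-preserving $f$ lifts to the structured mapping class group. In the non-spin case $\mathsf h_{n+1}(\mathrm{pt})=0$, so Theorem A applies.

In the spin case, Theorem A gives $\ker\alpha\subset\ker\mathcal{SE}$, and the reverse inclusion is the last proposition of [F]. So $\alpha(T_f)=0$ implies $f^*\simeq\mathrm{id}$. Conversely, if $f^*$ fixes a component, then $T_f$ has a psc metric and $\alpha(T_f)=0$. ∎

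## 5. A criterion for higher homotopy groups

From now on, cobordisms have dimension $n$ unless stated otherwise, and metrics are products near the boundary. A psc metric on $W\colon N_0\leadsto N_1$ with boundary values $g_0,g_1$ is *right stable* if gluing it on gives a weak equivalence
$$\mathcal R^+(V)_{g_1,g_2}\to\mathcal R^+(W\cup V)_{g_0,g_2}$$
for all $V$ and $g_2$. *Left stable* is the dual notion, and *stable* means both.

Right stability is invariant under isotopy, even with varying boundary values [ERW2, Lemma 2.3.4]. Directly from the definition, if $h$ is right stable, then $h\cup h'$ is right stable if and only if $h'$ is.

Let $\mathcal C$ be the $\theta$-cobordism category and $\mathcal P$ its psc version [ERW2]. We regard them as ∞-categories [Lu] and write $|\cdot|$ for classifying spaces. On mapping spaces, $\mathcal P\to\mathcal C$ has fibres $\mathcal R^+(W)_{g_0,g_1}$. So right stable morphisms are cocartesian, and left stable morphisms are cartesian.

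In $\mathcal C^\kappa\subset\mathcal C$, morphisms have $(W,N_1)$ $\kappa$-connected. In $\mathcal C^{\kappa,1}$, objects also have $N\to B$ 2-connected. The superscript "rst" restricts to right stable metrics. We use the following results, valid for $n\ge6$.

* **(C1)** For $\kappa=1,2$, we have $|\mathcal C^{\kappa,1}|\simeq|\mathcal C^\kappa|\simeq|\mathcal C|\simeq\Omega^{\infty-1}(MTG(n)\wedge B\pi_+)$. The last two equivalences hold with any space in place of $B\pi$. ([GMTW] and [GRW, Theorems 3.1 and 4.1], with the conventions of [ERW2].)
* **(C2)** $|\mathcal P^{2,1,\rm rst}|\simeq|\mathcal P^{2,\rm rst}|$ [ERW2, Theorem D].
* **(C3)** A cobordism $K\colon\emptyset\leadsto N$ with $(K,N)$ 2-connected has a right stable metric. If both pairs $(W,N_i)$ are 2-connected, then right and left stability on $W$ coincide, and any psc metric on one end extends to a stable metric [ERW1, Theorems D and E].
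* **(C4)** Let $X\times D^q$ be neatly embedded in codimension zero, with $X$ compact and $q\ge3$. The space of psc metrics equal to a fixed psc product $g_X+g_{\rm tor}$ near it is weakly equivalent to the space of all psc metrics with the same boundary values ([Ch, EF]; see [ERW2, §2.2]).

For $\xi\in\pi_jB\mathrm{Diff}^\theta(M)$, let $x_\xi\in\pi_{j+1}|\mathcal C|$ be its image under $B\mathrm{Diff}^\theta(M)\subset\mathcal C(\emptyset,\emptyset)\to\Omega|\mathcal C|$. Let $\Lambda\subset\pi_{j+1}|\mathcal C|$ be the image of $\pi_{j+1}(|\mathcal P^{2,\rm rst}|,\emptyset)$.

**Proposition 5.1.** *If $2\le j\le n-5$ and $x_\xi\in\Lambda$, then $\Theta_{j-1}(\xi)=0$.*

We first prove a homotopy-theoretic lemma. Let $0\le i\le2$, and let $X\to B$ be $i$-connected. Write $\mathcal A_i(X)$ for the ∞-category of finite complexes $K\to X$ of dimension at most $i$ such that $K\to B$ is $i$-connected.

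**Lemma 5.2.** *$|\mathcal A_i(X)|$ is contractible.*

*Proof.* A nonempty ∞-category with binary coproducts is weakly contractible. This settles $i=0$.

For $i\ge1$, consider the category of diagrams $A\to K\to X$ with $A\in\mathcal A_{i-1}(X)$ and $K\in\mathcal A_i(X)$. The projection to $K$ is a cocartesian fibration. Its fibres $\mathcal A_{i-1}(K)$ are weakly contractible by induction.

The projection to $A$ is a cartesian fibration. Its fibres are nonempty, because $\pi$ is finitely presented and $\pi_2B$ is finite. They have binary coproducts, given by the homotopy pushouts $K\cup_AK'$. Indeed, such a pushout has dimension at most $i$, and it is $i$-connected over $B$ by van Kampen's theorem.

Both projections are therefore weak equivalences, and the claim follows by induction. ∎

*Proof of Proposition 5.1.* **Step 1: stable metrics form a fibration.** Let $\mathcal C'=\mathcal C^{1,1}$. Equivalently, its objects and morphisms are those that are 2-connected over $B$. Let $\mathcal P'\subset\mathcal P$ consist of the stable morphisms over $\mathcal C'$.

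For $W$ in $\mathcal C'$, each module $\pi_2(W,N_i)$ is generated by finitely many classes from $\ker(\pi_2W\to\pi_2B)$. These have trivial normal bundles. Surgery on them makes both boundary inclusions 2-connected. By (C4), applied to $S^2\times D^{n-2}$ and $S^{n-3}\times D^3$, the surgeries identify the spaces of psc metrics, compatibly with all gluing maps.

So the second part of (C3) holds for every $W$ in $\mathcal C'$. It follows that $\mathcal P'\to\mathcal C'$ is both a left and a right fibration. It is therefore pulled back from $P\to C$, where $P=|\mathcal P'|$ and $C=|\mathcal C'|\simeq|\mathcal C|$.

**Step 2: a local system.** Let $\mathrm{Tw}$ denote the twisted arrow category, with morphisms $W\to U\cup W\cup V$. The left fibration
$$\mathrm{Tw}(\mathcal P)\to\mathcal P^{\rm op}\times_{\mathcal C^{\rm op}}\mathrm{Tw}(\mathcal C)\times_{\mathcal C}\mathcal P$$
classifies the functor $R(g_0,W,g_1)=\mathcal R^+(W)_{g_0,g_1}$. By stability, $R$ inverts all morphisms of
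$$\mathcal T=\mathcal P'^{\,\rm op}\times_{\mathcal C'^{\,\rm op}}\mathrm{Tw}(\mathcal C')\times_{\mathcal C'}\mathcal P'.$$
The map $|\mathrm{Tw}(\mathcal C')|\to C\times C$ is equivalent to the diagonal. So Step 1 gives $|\mathcal T|\simeq P\times_CP$, the homotopy pullback. Thus $R$ defines a fibration over $P\times_CP$.

**Step 3: cutting closed manifolds.** Let $\mathcal K\subset\mathcal C_{\emptyset/}$ and $\mathcal L\subset\mathcal C_{/\emptyset}$ be the full subcategories of manifolds that are handlebodies with handles of index at most 2 and are 2-connected over $B$. By general position, their boundaries and the cobordisms between them lie in $\mathcal C'$.

By (C3), objects of $\mathcal K$ have right stable metrics and objects of $\mathcal L$ have left stable metrics. Cocartesian and cartesian lifts are unique up to contractible choice. Taking boundary values therefore gives functors $a\colon\mathcal K\to\mathcal P'$ and $b\colon\mathcal L\to\mathcal P'$. Put
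$$\mathcal Z=\mathcal K^{\rm op}\times_{\mathcal C'^{\,\rm op}}\mathrm{Tw}(\mathcal C')\times_{\mathcal C'}\mathcal L .$$
Composition $(K,W,L)\mapsto K\cup W\cup L$ gives a map $|\mathcal Z|\to\mathcal C(\emptyset,\emptyset)$. Gluing in the metrics on $K$ and $L$ gives a natural equivalence
$$R(a(K),W,b(L))\simeq\mathcal R^+(K\cup W\cup L).$$
So the fibration with fibres $\mathcal R^+$ over $\mathcal C(\emptyset,\emptyset)$, pulled back to $|\mathcal Z|$, agrees with the pullback of $R$ along
$$|\mathcal Z|\to|\mathcal K|\times_C|\mathcal L|\to P\times_CP.\tag{3}$$

**Step 4: connectivity.** By isotopy extension, $\mathcal K(K,K')$ is the space of embeddings $K\to\operatorname{int}K'$ together with a homotopy of $\theta$-structures.

Let $K$ have a spine of dimension at most 2. By general position, the map from its embeddings to its immersions in any $n$-manifold is $(n-5)$-connected. By Smale–Hirsch theory, immersions with a homotopy of $\theta$-structures are equivalent to maps over $BG(n)\times B\pi$. Replacing this space by $B$ is a further $(n-3)$-connected map. Every finite 2-complex over $B$ has a $\theta$-thickening.

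Hence $\mathcal K\to\mathcal A_2(B)$ is essentially surjective and $(n-5)$-connected on mapping spaces. An essentially surjective functor that is $m$-connected on mapping spaces is an equivalence on homotopy $m$-categories. It therefore induces isomorphisms on $\pi_{\le m}$ of classifying spaces. By Lemma 5.2, $|\mathcal K|$ is $(n-5)$-connected. By symmetry, so is $|\mathcal L|$.

The fibre of $\mathcal Z\to\mathcal C(\emptyset,\emptyset)$ over $M$ is opposite to the category of pairs $(K,L)$ with a $\theta$-embedding $K\sqcup L\to M$. The complement lies in $\mathcal C'$ automatically, since $M\to B$ is 2-connected.

This category maps to $\mathcal A_2(M)^2$, and the functor is essentially surjective by general position. Its mapping spaces are homotopy fibres of maps between the embedding spaces above, so the functor is $(n-6)$-connected on them. By Lemma 5.2, the homotopy fibre of $|\mathcal Z|\to\mathcal C(\emptyset,\emptyset)$ over $M$ is $(n-6)$-connected. Thus $\xi$ lifts to $\pi_j|\mathcal Z|$, based at some $(K,W,L)$.

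**Step 5: conclusion.** The second map in (3) is a map of fibrations with fibre $\Omega C$, covering $|\mathcal K|\times|\mathcal L|\to P\times P$. Since $\pi_j(|\mathcal K|\times|\mathcal L|)=0$, the image of the lift of $\xi$ comes from a class in $\pi_j\Omega C$. Mapping on to
$$|\mathcal C_{\emptyset/}|\times_{|\mathcal C|}|\mathcal C_{/\emptyset}|\simeq\Omega|\mathcal C|$$
identifies this class as $x_\xi$.

The object $a(K)$ is joined to $\emptyset$ by a morphism of $\mathcal P^{2,\rm rst}$, and $\mathcal P^{2,1,\rm rst}\subset\mathcal P'$. So by (C2), the class $x_\xi\in\Lambda$ lifts to $\pi_{j+1}(P,a(K))$. By the long exact sequence, it maps to zero in $\pi_j(P\times_CP)$. The $\mathcal R^+(M)$-fibration over $S^j$ associated with $\xi$ is therefore trivial, which means $\Theta_{j-1}(\xi)=0$. ∎

## 6. Proof of Theorem C and Corollary D

Let $Q$ be a closed psc manifold with an isometric action of a compact Lie group. For a manifold $V$ with a principal bundle for that group, write $\hat V$ for the associated $Q$-bundle. A metric and a connection on $V$ give a connection metric on $\hat V$. If the base metric is multiplied by $t$, the scalar curvature is
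$$\mathrm{scal}_Q+t^{-1}\mathrm{scal}_V-t^{-2}|\mathsf A|^2,$$
where $\mathsf A$ is O'Neill's tensor. Positivity persists as $t$ increases, and it holds for large $t$ uniformly in compact families. So the space of metrics and connections making $\hat V$ psc is weakly contractible.

**Lemma 6.1.** *Let $V\colon N_0\leadsto N_1$ have dimension at least 6, with $(V,N_1)$ 2-connected. Then every psc connection metric on $\hat V$ is right stable.*

*Proof.* By isotopy invariance, it suffices to find one such metric. We choose all base metrics and connections first, and then make the fibre $Q$ small enough for all the resulting connection metrics to be psc.

By [W], $V$ is built from $N_0$ with handles $D^p\times D^q$, $q\ge3$. We may assume there is only one handle. We use a doubling argument in the spirit of [ERW1].

Let $A\cong D^p\times D^q$ be a tubular neighbourhood of the core, extended to $N_0$. Over $A$, take the bundle and connection to be trivial, and the base metric to be a product with a torpedo on $D^q$.

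Fix a cobordism $Z$ starting at $\hat N_1$, with a boundary condition at its other end. Let $\mathcal R_A\subset\mathcal R^+(\hat V\cup Z)$ consist of the metrics that agree with the chosen one near $\hat A$. By (C4), this inclusion is a weak equivalence. We must show that the gluing map $\mu\colon\mathcal R^+(Z)\to\mathcal R_A$ is one too.

The double $V^{\rm op}\cup_{N_0}V$ contains $A^{\rm op}\cup A=S^p\times D^q$. Surgery in the interior of this set produces $V^\sharp\cong N_1\times I$. Extend the trivial bundle over the surgery, and extend the base metric and connection arbitrarily. Gluing on $\hat V^{\rm op}$ and performing this replacement defines
$$\nu\colon\mathcal R_A\to\mathcal R^+(\hat V^\sharp\cup Z).$$
The composite $\nu\mu$ glues on a connection metric over a cylinder. That metric is isotopic to a product, so $\nu\mu$ is a weak equivalence.

Next, let $\mu'$ glue on another copy of $\hat V$. Put $U=(N_0\times[-1,0])\cup A$. The composite $\mu'\nu$ leaves the metric on $(\hat V\setminus\hat A)\cup Z$ unchanged. It replaces the rest by a fixed connection metric over a manifold $U'$, which arises from $U$ by two surgeries:

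* The first is on the attaching sphere in $N_0\times\{-\frac12\}$. It turns the cylinder into $V\cup V^{\rm op}$.
* The second is on the doubled core, which meets the belt sphere of the first surgery transversally in one point.

These surgeries cancel. They take place inside the disc $(S^{p-1}\times D^q\times[-1,0])\cup A$, over which the bundle is trivialised throughout. So $U'\cong U$ relative to the boundary, compatibly with the bundles.

Interpolate linearly between the base metrics and connections on $U'\cong U$. For small fibres, this is a homotopy from $\mu'\nu$ to the inclusion of $\mathcal R_A$ followed by the addition of a cylinder. So $\mu'\nu$ is a weak equivalence. Since $\nu\mu$ is one as well, so are $\nu$ and $\mu$. ∎

Fix a psc metric on the $G$-manifold
$$Y=\mathbb P\,\#\,(S^1\times S^{r-1}).$$
Its Euler characteristic is 1. Put $MG_m=\Sigma^mMTG(m)$, so that $MG=\operatorname{colim}_mMG_m$. Multiplication by $Y$ gives maps $\Sigma^rMG_{m-r}\to MG_m$. Denote their cofibres by $MG_m/Y$, and the colimit by $MG/Y$.

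**Lemma 6.2.** *For $m\ge r+3$, the map $MG_m/Y\to MG/Y$ is $(2m+2-r)$-connected.*

*Proof.* We have $MG_l/MG_{l-1}\simeq\Sigma^lBG(l)_+$. In homology this is the Gysin isomorphism, given by cap product with the relative Euler class. The cofibre of $MG_{l-1}/Y\to MG_l/Y$ is thus the cofibre of a map
$$\Sigma^lBG(l-r)_+\to\Sigma^lBG(l)_+ .$$
The Euler class of $\gamma_{l-r}\times TY$ is $e(\gamma_{l-r})\times e(TY)$. So in homology this map is $\chi(Y)=1$ times the map induced by $BG(l-r)\to BG(l)$, which is $(l-r)$-connected. The cofibre is therefore $(2l-r)$-connected. Apply this for all $l\ge m+1$. ∎

*Proof of Theorem C.* Put $j=k+1$. In both parts we have $j\le n-5$ and $j\le n+1-r$.

Let $Q$ be $Y$ with the trivial group, or $\mathbb P$ or $Y\times\mathbb P$ with the group $H$. Let $\mathcal D_Q$ be the category of $(n-\dim Q)$-dimensional $\theta$-cobordisms $V$ with $(V,N_1)$ 2-connected, equipped with a principal bundle, a metric and a connection making $\hat V$ psc.

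Suppose $n-\dim Q\ge6$. The metric and connection are contractible choices. So (C1) identifies $|\mathcal D_Q|$ with $\Omega^{\infty-1}$ of the corresponding Madsen–Tillmann spectrum. By Lemma 6.1, $V\mapsto\hat V$ is a functor $\mathcal D_Q\to\mathcal P^{2,\rm rst}$. Hence $\Lambda$ contains the image of $\pi_{j+1}|\mathcal D_Q|$.

The Pontryagin–Thom maps to bordism, absolute and relative, send a family to its total space. So these functors induce multiplication by $Y$ and the transfer $\Psi$ in bordism. Write $\bar x$ for the bordism class of $x\in\pi_{j+1}|\mathcal C|$. Then $\bar x_\xi=[E_\xi]$.

**Part 1.** By Lemma 6.2, the map
$$\pi_{j+1}(|\mathcal C|,|\mathcal D_Y|)=(MG_n/Y)_{n+j}(B\pi)\longrightarrow(MG/Y)_{n+j}(B\pi)\tag{4}$$
is injective. If $\bar x=0$, then $x$ therefore comes from $|\mathcal D_Y|$ and lies in $\Lambda$. By Proposition 5.1, $\Theta_k(\xi)$ depends only on $[E_\xi]$.

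Suppose $o[E_\xi]$ has finite order. By Lemma 4.1, $N[E_\xi]=\Psi(y)$ for some $N>0$. Put $m=n-r$. The map $BG(m)\to BG$ is onto in rational homology through degree $2m+1$, and $m+j\le2m+1$. After replacing $N$ by a multiple, $y$ therefore lifts to $\pi_{j+1}|\mathcal D_{\mathbb P}|$.

The image of this lift lies in $\Lambda$, and it differs from $Nx_\xi$ by a class with trivial bordism class. So $Nx_\xi\in\Lambda$, and $N\Theta_k(\xi)=0$.

**Part 2.** By Lemma 4.1 and the paragraph before it, it suffices to show that $\bar x=\Psi(y)$ implies $x\in\Lambda$. Since $n-2r\ge6$, we may use the commutative square
$$\begin{array}{ccc}\mathcal D_{Y\times\mathbb P}&\longrightarrow&\mathcal D_{\mathbb P}\\ \downarrow&&\downarrow\\ \mathcal D_Y&\longrightarrow&\mathcal P^{2,\rm rst}.\end{array}$$
The horizontal functors multiply by $Y$, and the vertical ones take total spaces of $\mathbb P$-bundles. Since $j\le n-2r+2$, Lemma 6.2 shows that
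$$\pi_{j+1}(|\mathcal D_{\mathbb P}|,|\mathcal D_{Y\times\mathbb P}|)=(MG_{m}/Y)_{m+j}(B\pi\times BH)\longrightarrow(MG/Y)_{m+j}(B\pi\times BH)$$
is onto. Choose a preimage $z$ of the class of $y$.

The images of $z$ and $x$ in $\pi_{j+1}(|\mathcal C|,|\mathcal D_Y|)$ both map to the class of $\Psi(y)$ under the injection (4). So they are equal. By the square, the image of $z$ comes from $\pi_{j+1}(|\mathcal P^{2,\rm rst}|,|\mathcal D_Y|)$. Hence $x$ vanishes in $\pi_{j+1}(|\mathcal C|,|\mathcal P^{2,\rm rst}|)$, which says that $x\in\Lambda$. Proposition 5.1 completes the proof. ∎

*Proof of Corollary D.* If $\Theta_k(\xi)$ is trivial, the associated $\mathcal R^+(M)$-fibration has a section, which is a fibrewise psc metric. Shrinking the fibres then gives a psc metric on $E_\xi$, so $\alpha(E_\xi)=0$ in the spin case. Theorems A and C(2) give the remaining implication. In the non-spin case $\mathsf h_{n+k+1}(\mathrm{pt})=0$, and Theorem C(2) applies to every $\xi$. ∎
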